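# Fröberg's conjecture and minimal free resolutions for many general forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fröberg's conjecture for $r\ge 2^{n-1}$ general forms of the same degree $d$ in $n$ variables, for every $d$ and in every characteristic. For any number of general forms of arbitrary degrees $\ge d$, in any number of variables, we prove it in all degrees up to $2d-1-\sqrt{d\log d}$. In characteristic zero we also determine the minimal free resolution of $r\ge r_0(n)$ general forms of any common degree, and show that it has no ghost terms. The main tool is a bound for the dimension of catalecticant rank loci that is linear in the rank.

## 1. Introduction

Let $k$ be an infinite field and $R=k[x_1,\dots,x_n]$ with $n\ge2$. Throughout, $m=n-1$ and $N_t=\dim R_t$, so that $N_t=\binom{t+m}{m}$ for $t\ge0$ and $N_t=0$ for $t<0$. Let $I=(f_1,\dots,f_r)$ be generated by general forms of positive degrees
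$$d=d_1\le d_2\le\dots\le d_r .$$

Migliore and Miró-Roig [MM1] start from two long-standing problems: find the Hilbert function of $R/I$, and find its minimal free resolution.

### Previous results

Fröberg [Fr] conjectured in 1985 that the Hilbert series of $R/I$ is
$$\left[\frac{\prod_i(1-t^{d_i})}{(1-t)^n}\right],$$
where the bracket truncates a series at its first non-positive coefficient. This is clear for $r\le n$. It is known for $n=2$ [Fr], for $n=3$ (Anick [An]), and for $r=n+1$ in characteristic zero (Stanley [St], Watanabe [Wt]). For forms of equal degree $d$ there are the following partial results.

* Hochster and Laksov [HL] proved it in degree $d+1$. Criteria for further degrees were given by Aubry [Au] and by Migliore and Miró-Roig [MM2].
* Nenashev [Ne] proved it in degree $d+l$ when $r$ differs from $N_{d+l}/N_l$ by at least $N_l$. See [BC] for a version with unequal degrees.
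* Boij, Dannetun and Lundqvist [BDL] recently proved it in degree $d+2$ for $d>2$, and up to degree $2d-1$ when $n$ is sufficiently large in terms of $d$. In degree $d+l$ their criterion needs $N_{d+l}\ge N_l^2$, which for fixed $n$ means $l=O(\sqrt d)$.
* Fröberg, Ottaviani and Shapiro [FOS] showed that $2^{n-1}$ general complex forms of degree $d$ generate all of $R_{2d}$.
* For $n=4$, Wang [Wa] has computer-assisted results for $d\le 9$ and for $r=6$, $d\le30$, and asymptotic results for $r=6$ outside a window of degrees.

To our knowledge, there was no pair $(n,r)$ with $n\ge4$ and $r\ge n+2$ for which the conjecture was known for all $d$.

Less is known about resolutions. A *ghost term* is a summand $R(-t)$ that occurs in two consecutive modules of the minimal resolution. Iarrobino's Thin Resolution Conjecture [Ia] predicts that there are none, except those forced by Koszul relations. It was disproved for unequal degrees in [MM1]. That paper computes many resolutions with $r=n+1$ and conjectures that $n+1$ forms of equal degree give no ghost terms. The equal-degree conjecture is stated for all $r>n$ in [FL, Conjecture 2].

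### New results

**Theorem A.** *Fröberg's conjecture holds whenever the smallest degree occurs at least $2^{n-1}$ times among $d_1,\dots,d_r$. In particular it holds for $r\ge 2^{n-1}$ forms of any common degree.*

So for each $n$ the equal-degree conjecture is settled for all but finitely many $r$. For $n=4$ in characteristic zero, only $r=6$ and $r=7$ remain.

The next theorem places no restriction on the number of forms or on their degrees. Note that there are no Koszul relations in degrees below $2d$.

**Theorem B.** *Fröberg's conjecture holds in degree $e$ in each of the following cases:*

(a) $e\le 2d-n/2$;

(b) $e\le 2d-1$ *and* $n\ge 2d$;

(c) $e\le 2d-1-\sqrt{d\log d}$.

**Theorem C.** *Let $\operatorname{char}k=0$. For every $n$ there is a number $r_0(n)$ such that, for all $r\ge r_0(n)$ and all $d$, the ideal $I$ of $r$ general forms of degree $d$ has no ghost terms.*

*Explicitly, if $r\ge N_d$ then $I=(x_1,\dots,x_n)^d$, which has a linear resolution. Otherwise let $l$ be the least integer with $rN_l\ge N_{d+l}$ and $l\ge 0$. Put $e=d+l$ and*
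$$\Delta_p=\binom mp\left(\frac{e\,N_e}{e+p}-r\,\frac{l\,N_l}{l+p}\right),\qquad 0\le p\le m .$$
*Then the graded Betti numbers of $R/I$ are*
$$\beta_{0,0}=1,\quad \beta_{1,d}=r,\quad \beta_{p+1,e+p}=\max(\Delta_p,0),\quad \beta_{p+2,e+p}=\max(-\Delta_p,0),$$
*and all others vanish.*

Theorem C is the analogue for forms of the Hirschowitz–Simpson theorem [HS] on the resolution of many general points. We do not make $r_0(n)$ explicit. We also do not settle Fröberg's conjecture in full, or the ghost term conjecture for small $r$ such as $r=n+1$.

### The method

The arguments of [HL] and [BDL] count possible syzygies. We count linear functionals that vanish on $I_e$. For $\varphi\in R_e^*$, let $h_l(\varphi)$ be the rank of the catalecticant pairing $R_l\times R_{e-l}\to k$, $(u,v)\mapsto\varphi(uv)$. The key estimate is the following.

**Theorem D.** *Let $0\le l\le d$ with $d\geq 1$, let $e=l+d$, and let $Z_h=\{\varphi\in R_e^*: h_l(\varphi)=h\}$. Then*
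$$\dim Z_h\le \max\bigl(2^{m},\,N_e/N_l\bigr)\,h .$$
*Moreover $\dim Z_h\le (N_e/N_l)\,h$ if*
$$\text{(i) }\ l(m-1)\le e(d-l-1)\qquad\text{or}\qquad \text{(ii) }\ nN_d\ge 2(l+n)N_l .$$

Section 2 deduces Theorems A and B from Theorem D. Section 3 proves Theorem D, and Section 4 proves Theorem C.

The statements about general forms reduce to the non-vanishing of minors, which are integer polynomials in the coefficients of the $f_i$. We may therefore assume that $k$ is algebraically closed, and in Section 4 that $k=\mathbb C$.

## 2. Counting functionals

We work with modules, since Section 4 needs this generality. Let $M$ be a finitely generated graded $R$-module and fix $e=l+d$. For $\varphi\in M_e^*$, let $h_t(\varphi)$ be the rank of the pairing
$$M_t\times R_{e-t}\to k,\qquad(\sigma,u)\mapsto\varphi(u\sigma).$$
Let $Z_h\subset M_e^*$ be the locally closed set where $h_l=h$. For $\varphi\in Z_h$, let $K_\varphi\subset M_l$ and $J_\varphi\subset R_d$ be the two kernels of the pairing with $t=l$. Both have codimension $h$.

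**Lemma 2.1.** *Suppose that $\dim Z_h\le c+\sum_i h_{e-d_i}(\varphi)$ for every $h$ and every $\varphi\in Z_h$. Then $\dim (M/IM)_e\le c$ for general $f_1,\dots,f_r$.*

*Proof.* Let $P=\prod_iR_{d_i}$ and
$$X=\{(f,\varphi)\in P\times M_e^*:\ \varphi(f_iM_{e-d_i})=0\text{ for all }i\}.$$
The fibre of $X$ over $\varphi$ is a linear subspace of $P$ of codimension $\sum_ih_{e-d_i}(\varphi)$. So the part of $X$ over each $Z_h$ has dimension at most $\dim P+c$. The fibre of $X$ over $f$ is $(M/IM)_e^*$. Hence the general such fibre has dimension at most $c$. ∎

The next lemma is the standard tangent space computation for rank loci; compare [IK, Chapter 3].

**Lemma 2.2.** *The dimension of $Z_h$ at $\varphi$ is at most $\dim M_e-\dim (J_\varphi K_\varphi)$.*

*Proof.* Choose bases in which the pairing of $\varphi$ has matrix $\operatorname{diag}(1_h,0)$. If $\psi$ is tangent to $Z_h$ at $\varphi$, then the $(h+1)$-minors of the pairing of $\varphi+\epsilon\psi$ vanish modulo $\epsilon^2$. So the lower right block of the matrix of $\psi$ is zero. That is, $\psi(J_\varphi K_\varphi)=0$. ∎

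Until Section 4 we take $M=R$. Then $t\mapsto h_t(\varphi)$ is the Hilbert function of $R/\operatorname{Ann}\varphi$, where
$$(\operatorname{Ann}\varphi)_t=\{u\in R_t:\varphi(uR_{e-t})=0\}.$$
In particular $K_\varphi R_{d-l}\subset J_\varphi$ when $l\le d$.

**Lemma 2.3.** *Let $d=d_1$, $l\ge 0$ and $e=l+d$. If $\dim Z_h\le(N_e/N_l)h$ for all $h$, then*
$$\dim(R/I)_e=\max\Bigl(0,\ N_e-\sum_iN_{e-d_i}\Bigr).\tag{1}$$

*Proof.* We first note that $h_t(\varphi)/N_t$ is non-increasing in $t\ge0$. It is the probability that a uniformly random monomial of degree $t$ lies outside an initial ideal of $\operatorname{Ann}\varphi$. Deleting one of the $t+1$ factors of a uniform monomial of degree $t+1$ at random gives a uniform monomial of degree $t$. A divisor of a monomial outside an ideal is outside the ideal, and the claim follows.

Now let $\varphi\in Z_h$ and $\rho=h/N_l\in[0,1]$. Since $e-d_i\le l$, we have $h_{e-d_i}(\varphi)\ge\rho N_{e-d_i}$. Therefore
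$$\dim Z_h-\sum_ih_{e-d_i}(\varphi)\le\rho\Bigl(N_e-\sum_iN_{e-d_i}\Bigr).$$
Lemma 2.1 gives the inequality $\le$ in (1). The opposite inequality is trivial. ∎

For $e<2d$, formula (1) is Fröberg's prediction. Indeed, the untruncated coefficient is $N_e(1-\sum_iN_{e-d_i}/N_e)$, and each ratio $N_{e-d_i}/N_e$ is non-decreasing in $e$. Degrees $e<d$ are trivial. We will also use
$$\frac{N_{2t+1}}{N_t}=\prod_{i=1}^m\frac{2t+1+i}{t+i}\le 2^m.\tag{2}$$

**Proof of Theorem A, assuming Theorem D.** Let $d\le e\le 2d-1$ and $l=e-d$.

If $N_e\ge2^mN_l$, then Theorem D and Lemma 2.3 give (1).

If $N_e<2^mN_l$, then Theorem D gives $\dim Z_h\le 2^mh$. Apply Lemma 2.1 with $c=0$ to $2^m$ of the forms of degree $d$. It gives $(R/I)_e=0$, which is again (1).

By (2), the right side of (1) is zero for $e=2d-1$. So both $R/I$ and the predicted series vanish from that degree on. ∎

**Proof of Theorem B, assuming Theorem D.** Let $l=e-d\ge0$ and $g=d-l=2d-e\ge1$. By Lemma 2.3 it suffices to check (i) or (ii).

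In case (a) we have $g\ge n/2$. So $e(g-1)\ge 2l(n/2-1)=l(m-1)$, which is (i).

For the other cases, note that
$$\frac{N_d}{N_l}=\prod_{t=l+1}^d\Bigl(1+\frac mt\Bigr)\ge\frac{l+n}{l+1}\Bigl(1+\frac md\Bigr)^{g-1}.$$
Since $l+1\le d$, condition (ii) holds whenever $n(1+m/d)^{g-1}\ge 2d$. This proves (b).

In case (c) we may assume $m\ge2g$, by (a). Since $1+2x\ge\exp(x)$ on $[0,1]$,
$$(1+m/d)^{g-1}\ge\exp\bigl(g(g-1)/d\bigr)\ge d .$$
So (ii) holds. ∎

## 3. Proof of Theorem D

Put $g=d-l$, so that $e=2l+g$.

### 3.1. Reduction to sumsets

Let
$$P_t=\{c\in\mathbb Z^m:\ 0\le c_1\le\dots\le c_m\le t\},$$
ordered componentwise. We identify a monomial of degree $t$ with the $c\in P_t$ for which $c_j$ is its total degree in $x_1,\dots,x_j$. Multiplication of monomials becomes addition. An *up-set* is a subset closed under going up in the order.

**Lemma 3.1.** *For every $\varphi\in Z_h$ there are up-sets $A\subset P_l$ and $B\subset P_d$, each with complement of size $h$, such that $A+P_g\subset B$ and*
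$$\dim_\varphi Z_h\le N_e-|A+B| .$$

*Proof.* Let $A$ and $B$ be the sets of leading monomials of $K_\varphi$ and $J_\varphi$ for some monomial order. Every element of $A+B$ is a leading monomial of $J_\varphi K_\varphi$. By Lemma 2.2, these sets have all the stated properties, except that they need not be up-sets. We correct this by the compression method of additive combinatorics (cf. [BL]).

A *$j$-line* in $P_t$ is obtained by fixing all coordinates except $c_j$. Then $c_j$ runs over $[c_{j-1},c_{j+1}]$, where $c_0=0$ and $c_{m+1}=t$. For $S\subset P_t$, define $C_jS$ by replacing the intersection of $S$ with each $j$-line by the same number of top elements of that line.

The sum of two $j$-lines is a $j$-line. Top segments of sizes $s,s'\ge1$ add up to the top segment of size $s+s'-1$. Arbitrary sets of integers of sizes $s,s'$ have at least $s+s'-1$ sums. Hence
$$C_jS+C_jS'\subset C_j(S+S').$$
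Also $C_j$ preserves sizes and inclusions, and $C_jP_g=P_g$. So replacing $(A,B)$ by $(C_jA,C_jB)$ preserves all the stated properties.

A nontrivial compression increases the total of all coordinates. After finitely many steps, $A$ and $B$ are therefore fixed by every $C_j$. Such sets are up-sets: if $c<c'$ in $P_t$, then raising $c$ by one in the last coordinate where they differ gives an element of $P_t$ that is still $\le c'$. ∎

We fix such $A$ and $B$, and bound $N_e-|A+B|$.

### 3.2. Comparing two urns

For $c\in P_l$, let $\nu_i(c)$ be the number of coordinates equal to $i$. Given positive reals $\theta_0,\dots,\theta_l$, give $c$ the weight
$$\prod_{i=0}^l\binom{\nu_i+\theta_i-1}{\nu_i}.$$
The total weight is $\binom{\sum\theta_i+m-1}{m}$.

The resulting probability distribution is that of the sorted outcome of $m$ draws from the *Pólya urn* $(\theta_0,\dots,\theta_l)$. In this urn, each draw picks a colour $i$ with probability proportional to $\theta_i$ plus the number of earlier draws of colour $i$. The urn $(1,\dots,1)$ gives the uniform distribution on $P_l$. Conditionally on $\nu_0$, the nonzero coordinates are distributed as $m-\nu_0$ sorted draws from the urn $(\theta_1,\dots,\theta_l)$.

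For real $\gamma\ge0$ put
$$a_l(\gamma)=\frac1{N_l}\binom{2l+\gamma+m}{m}=\prod_{i=1}^m\frac{2l+\gamma+i}{l+i}.$$
Thus $a_l(g)=N_e/N_l$. Consider the condition
$$l(m-1)\le(2l+\gamma)(\gamma-1),\qquad\text{equivalently}\qquad l(m+1-2\gamma)\le\gamma(\gamma-1).\tag{3}$$
If $\gamma\ge1$, the second form shows that (3) is preserved when $l$ or $m$ decreases. For $l,m\ge1$ and $\varepsilon=2l+\gamma$ we have
$$\frac{a_{l-1}(\gamma)}{a_l(\gamma)}=\frac{\varepsilon(\varepsilon-1)(l+m)}{(\varepsilon+m)(\varepsilon+m-1)\,l}.$$
The numerator minus the denominator equals $m\bigl(\varepsilon(\gamma-1)-l(m-1)\bigr)$. Hence
$$(3)\iff a_{l-1}(\gamma)\ge a_l(\gamma).\tag{4}$$

**Lemma 3.2.** *Let $l,m\ge0$ and $\gamma\ge1$ satisfy (3). Let $X\in P_l$ be drawn from the urn $(2,\dots,2,\gamma+1)$, and let $Y\in P_l$ be uniform. Then $X$ and $Y$ can be coupled so that $X\ge Y$.*

*Proof.* We use induction on $l$, for all $m$ at once. The cases $l=0$ and $m=0$ are trivial.

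Let $\alpha=\nu_0(X)$ and $\beta=\nu_0(Y)$. For $0\le i\le m$, the ratio $q_i=\Pr(\alpha=i)/\Pr(\beta=i)$ is proportional to
$$(i+1)\binom{m-i+\varepsilon-2}{m-i}\Big/\binom{m-i+l-1}{m-i}.$$
Therefore
$$\frac{q_{i+1}}{q_i}=\frac{i+2}{i+1}\cdot\frac{m-i+l-1}{m-i+\varepsilon-2}.$$
Since $\varepsilon-2\ge l-1$, both factors are non-increasing in $i$. So the sequence $(q_i)$ is unimodal.

Also $q_0=a_{l-1}(\gamma)/a_l(\gamma)\ge1$ by (4). Thus $\Pr(\alpha=i)-\Pr(\beta=i)$ is nonnegative on an initial interval and negative afterwards. These differences sum to zero, so $\Pr(\alpha\le i)\ge\Pr(\beta\le i)$ for all $i$. We may therefore couple so that $\alpha\le\beta$.

Condition on $\alpha$ and $\beta$. The nonzero coordinates of $X$ are $m-\alpha$ draws from the urn $(2,\dots,2,\gamma+1)$ on the colours $1,\dots,l$. Those of $Y$ are $m-\beta$ draws from the urn $(1,\dots,1)$ on the same colours. By induction, we can couple so that the first $m-\beta$ draws for $X$, once sorted, dominate those for $Y$. Then continue the urn for $X$ for $\beta-\alpha$ more draws. The remaining $\beta$ coordinates of $Y$ are zero, and the remaining $\beta$ coordinates of $X$ are nonnegative. Hence $X\ge Y$ after sorting. ∎

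### 3.3. The general bound, and case (i)

Define $\pi:P_e\to P_l$ by
$$\pi(w)_j=\min\bigl(l,\lfloor w_j/2\rfloor\bigr).$$
We claim that $\pi(w)\in A$ implies $w\in A+B$. Put $w'_j=\min(w_j,2l)$. Then, coordinatewise,
$$w=\lfloor w'/2\rfloor+\lceil w'/2\rceil+(w-w').$$
The first summand is $\pi(w)\in A$. The second lies in $P_l$ and dominates the first, so it is in $A$. The third lies in $P_g$. Since $A+P_g\subset B$, the claim follows.

Under $y\mapsto\min(l,\lfloor y/2\rfloor)$, each value $i<l$ has two preimages in $\{0,\dots,e\}$, and the value $l$ has $g+1$. Hence $|\pi^{-1}(c)|=W_g(c)$, where
$$W_\gamma(c)=\binom{\nu_l+\gamma}{\nu_l}\prod_{i<l}(\nu_i+1).$$
This is the weight of $c$ for the urn $(2,\dots,2,\gamma+1)$. It is non-decreasing in $\gamma$, and its total over $P_l$ is $a_l(\gamma)N_l$.

Suppose that $\gamma\ge\max(g,1)$ satisfies (3). Since $A$ is an up-set, Lemma 3.2 gives
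$$N_e-|A+B|\le\sum_{c\notin A}W_\gamma(c)=a_l(\gamma)N_l\Pr(X\notin A)\le a_l(\gamma)N_l\Pr(Y\notin A)=a_l(\gamma)\,h.\tag{5}$$

Condition (i) says that (3) holds for $\gamma=g$, and it forces $g\ge1$. So (5) proves Theorem D in case (i).

For the general bound, choose the real number $\gamma\ge g$ with
$$a_l(\gamma)=\max(2^m,N_e/N_l).$$
Then $\gamma\ge1$, since otherwise every factor of $a_l(\gamma)$ would be less than $2$. If (3) failed for $l$, it would fail for every $t\geq l$ in place of $l$. By (4), the sequence $a_l(\gamma),a_{l+1}(\gamma),\dots$ would then be strictly increasing. Its limit is $2^m$, which contradicts $a_l(\gamma)\ge2^m$. So (3) holds, and (5) gives the general bound.

### 3.4. Case (ii)

This case is used only for parts (b) and (c) of Theorem B.

Let $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_e$ be independent and uniform in $[0,1]$. Write $\xi_{(1)}\le\dots\le\xi_{(m)}$ for the sorted $\xi_j$. For $S\subset\{1,\dots,e\}$ put
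$$c(S)_j=\#\{i\in S:\eta_i<\xi_{(j)}\}.$$
Then $c(S)$ is uniform on $P_{|S|}$, and $c$ is additive on disjoint sets. It is non-decreasing in each $\xi_j$ and non-increasing in each $\eta_i$.

Split $\{1,\dots,e\}$ into sets of sizes $l,l,g$, and let $u,v,z$ be the corresponding values of $c$. If $u+v+z\notin A+B$, then one of the following holds:

* $u\notin A$ and $v\notin A$;
* $u\in A$ and $v+z\notin B$;
* $v\in A$ and $u+z\notin B$.

Let $\rho=h/N_l$. Harris's inequality [Ha] says that an increasing and a decreasing event of independent real random variables are negatively correlated. Apply it to the variables $\xi_j$ and $-\eta_i$. It shows that each of the last two events has probability at most
$$(1-\rho)\,\frac h{N_d}=\rho(1-\rho)\frac{N_l}{N_d}.$$

For the first event we use a known eigenvalue computation (cf. [KZ]). Let $T$ be the operator $(T\phi)(u)=\mathbb E[\phi(v)\mid u]$ on functions on $P_l$. It is self-adjoint, because $(u,v)$ is exchangeable.

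Let $\bar u,\bar v\in\mathbb N^n$ be the exponent vectors of $u,v$. Given $\xi$, they are independent multinomial vectors, whose probabilities are the $n$ spacings of $\xi$. Given $\bar u$, the spacings have the Dirichlet distribution with parameters $\bar u_i+1$. Write $(x)_j$ and $x^{(j)}$ for falling and rising factorials. For $\sum j_i=j\le l$, the multinomial and Dirichlet moment formulas give
$$\mathbb E\Bigl[\prod_i(\bar v_i)_{j_i}\Bigm|u\Bigr]=\lambda_j\prod_i(\bar u_i+1)^{(j_i)},\qquad\lambda_j=\frac{(l)_j}{(l+n)^{(j)}}.$$
So $T$ preserves the polynomial functions of degree $\le j$, and acts on them as $\lambda_j$ modulo lower degree. Every function on $P_l$ is a polynomial of degree $\le l$. Thus on the orthogonal complement of the constants, all eigenvalues of $T$ are at most $l/(l+n)$. It follows that
$$\Pr(u\notin A,\ v\notin A)\le\rho^2+\frac l{l+n}\,\rho(1-\rho).$$

Adding the three probabilities gives
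$$\frac{N_e-|A+B|}{N_e}\le\rho^2+\rho(1-\rho)\Bigl(\frac l{l+n}+\frac{2N_l}{N_d}\Bigr).$$
Under (ii) the last bracket is at most $1$, so the right side is at most $\rho$. This completes the proof of Theorem D, and hence of Theorems A and B. ∎

## 4. The minimal free resolution

Now $k=\mathbb C$. Let $V=R_1$, and let $\partial$ be the Koszul differential on $\Lambda^\bullet V\otimes R$. For $0\le p\le m$ put
$$M^p_t=\ker\bigl(\partial:\Lambda^pV\otimes R_t\to\Lambda^{p-1}V\otimes R_{t+1}\bigr)=H^0(E(t)),\qquad E=\Omega^p_{\mathbb P^m}(p).$$
We use the following standard facts.

* $E$ is a subbundle of the trivial bundle $\Lambda^pV\otimes\mathcal O$. It has rank $b=\binom mp$ and slope $-p/m$.
* For $t\ge1$ we have $M^p_t=\partial(\Lambda^{p+1}V\otimes R_{t-1})=R_{t-1}M^p_1$. This is the irreducible $GL(V)$-module of hook shape $(t,1^p)$. It generates $E(t)$, and
$$\dim M^p_t=b\,N_t\,\frac t{t+p}.\tag{6}$$
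* $E$ is an irreducible homogeneous bundle, so it is slope stable by the theorem of Ramanan and Umemura [Ra, Um]. That is, a subsheaf of rank $s$ with $0<s<b$ and of degree $-j$ satisfies $jm>sp$.

Theorem C will follow from the next statement.

**Proposition 4.1.** *There is a constant $C=C(n)$ with the following property. If $l\ge1$ and $d\ge Cl$, then for all $p$ and $r$, and for general $f_1,\dots,f_r\in R_d$, the map*
$$\mu_p:(M^p_l)^r\to M^p_{l+d},\qquad(\sigma_i)\mapsto\sum_if_i\sigma_i,$$
*has maximal rank.*

### 4.1. Three lemmas

The first lemma improves Theorem D when $e/l$ is large and the rank is not full.

**Lemma 4.2.** *If $1\le l\le e/2$ and $0\le D<N_l$, then*
$$\dim\{\varphi\in R_e^*:h_l(\varphi)\le D\}\le2^{m+1}(e/l)^{m-1}D .$$

*Proof.* Let $\varphi\neq0$ be in this set. Since $h_l(\varphi)<N_l$, its Macaulay representation has the form
$$h_l(\varphi)=\sum_{t=t_0}^l\binom{t+c_t}{c_t},\qquad t_0\ge1,\quad 0\le c_{t_0}\le\dots\le c_l\le m-1 .$$
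Let $i=\lfloor e/2\rfloor$. Iterating Macaulay's growth theorem [BH, Theorem 4.2.10] gives
$$h_i(\varphi)\le\sum_{t=t_0}^l\binom{t+i-l+c_t}{c_t}.$$
The terms of this sum are non-decreasing in $t$, so those with $t>l/2$ make up at least half of it. Each of those is at most $(2i/l)^{m-1}\binom{t+c_t}{c_t}$. Hence $h_i(\varphi)\le2(e/l)^{m-1}D$.

By Theorem D and (2), the set where $h_i=h$ has dimension at most $2^mh$. The lemma follows. ∎

Fix $p$ and write $M=M^p$. For a subspace $K\subset M_l$, let $\operatorname{rk}K$ be the largest number of $R$-linearly independent elements of $K$.

**Lemma 4.3.** *If $l\ge1$ and $0\ne K\subsetneq M_l$, then $\dim K/\dim M_l<\operatorname{rk}K/b$.*

*Proof.* The function $\delta(K)=\operatorname{rk}K/b-\dim K/\dim M_l$ is $GL(V)$-invariant and satisfies
$$\delta(K+K')+\delta(K\cap K')\le\delta(K)+\delta(K').$$
So its minimizers are closed under sums and intersections. The largest minimizer is invariant, hence is $0$ or $M_l$. In either case the minimum is $0$.

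Let $K_0$ be a nonzero minimizer of least dimension. Given any minimizer, a translate of $K_0$ is either contained in it or meets it in $0$. The translates span $M_l$, so $M_l=K_1\oplus\dots\oplus K_t$ for certain translates $K_i$.

Since $\delta(K_i)=0$, the ranks of the $K_i$ add up to $b$. The subsheaves they generate have sum $E(l)$, and this sum is direct because the ranks add up. A stable bundle is indecomposable, so $t=1$ and $K_0=M_l$. Thus $0$ and $M_l$ are the only minimizers. ∎

**Lemma 4.4.** *Let $F\subset E$ be a saturated subsheaf of rank $s\ge1$ and degree $-j$.*

(a) *There are integers $j_1,\dots,j_s\ge0$ with sum $j$ such that $\dim H^0(F(t))\le\sum_\alpha N_{t-j_\alpha}$ for all $t$.*

(b) *$H^0(F(j))$ contains $s$ elements that are linearly independent over $R$.*

*Proof.* Put $U=\Lambda^pV$. Then $F$ is saturated in $U\otimes\mathcal O$.

(a) A suitable coordinate projection embeds $F$ in $\mathcal O^s$. The coordinate flag then filters $F$ with quotients that are nonzero ideal sheaves. Write their degrees as $-j_\alpha$, so that $\sum j_\alpha=j$. All sections of the twists of the $\alpha$-th ideal sheaf are divisible by a fixed form of degree $j_\alpha$. This gives the bound.

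(b) The inclusion induces a map $\det F=\mathcal O(-j)\to\Lambda^sU\otimes\mathcal O$. This is a Plücker vector $\omega\in\Lambda^sU\otimes R_j$ for the generic fibre of $F$. The contractions of $\omega$ with $\Lambda^{s-1}U^*$ lie in $U\otimes R_j$ and span that generic fibre. Since $F$ is saturated, they are sections of $F(j)$. ∎

### 4.2. Proof of Proposition 4.1

Put $e=l+d$ and $a=\dim M_e/\dim M_l$, and use the notation of Section 2 for the module $M$. We show that for $d/l$ large enough,
$$\dim Z_h\le ah\quad\text{for all }h.\tag{7}$$
This suffices. It gives
$$\dim Z_h-rh\le (a-r)h\le\max(0,\ \dim M_e-r\dim M_l),$$
and Lemma 2.1 then shows that $\mu_p$ has maximal rank.

Suppose that, for some fixed $p$, (7) fails along a sequence of triples $(l,d,h)$ with $d/l\to\infty$. All asymptotic notation below refers to this sequence, with constants depending only on $n$.

For each triple choose an irreducible locally closed set $Z\subset Z_h$ with $\dim Z>ah$. After shrinking $Z$, we may assume that $s=\operatorname{rk}K_\varphi$ is constant on it. After passing to a subsequence, $s$ is the same for all triples, and either $l$ is constant or $l\to\infty$.

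Put $q=\dim K_\varphi=\dim M_l-h$. We have $h\ge1$, because $Z_0=\{0\}$. Since $K_\varphi$ contains $s$ independent elements,
$$\dim (J_\varphi K_\varphi)\ge s\dim J_\varphi=s(N_d-h).$$
Lemma 2.2 and the identity $\dim M_e=a(h+q)$ now give $aq>s(N_d-h)$. In particular $q\geq 1$ and $s\ge1$. We have $N_d/N_e\to1$, $h/N_e\to0$ and $\dim M_e\le bN_e$. Dividing by $\dim M_e$, we obtain
$$\frac q{\dim M_l}\ge\frac sb-o(1).\tag{8}$$

If $l$ is constant, the left side of (8) takes only finitely many values. By Lemma 4.3 each is less than $s/b$, a contradiction.

So $l\to\infty$, and $a\sim(e/l)^m$. In particular $(e/l)^{m-1}=o(a)$. Put
$$D=sN_l-q .$$
Lemma 4.3 and (6) give $D\ge0$, and (8) gives $D=o(N_l)$. We distinguish two cases.

**Case 1: $s=b$.** Here $h\le D$, so eventually $h<N_{l-1}$. Let $(\sigma_\alpha)$ be a basis of $M_1$. Since $M_e=R_{e-1}M_1$, a functional $\varphi\in Z$ is determined by the functionals
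$$\varphi_\alpha\in R_{e-1}^*,\qquad\varphi_\alpha(u)=\varphi(u\sigma_\alpha).$$
Each satisfies $h_{l-1}(\varphi_\alpha)\le h$. By Lemma 4.2,
$$\dim Z=O\bigl((e/l)^{m-1}h\bigr)=o(a)\,h .$$
This contradicts $\dim Z>ah$.

**Case 2: $s<b$.** For $\varphi\in Z$, let $F\subset E$ be the saturation of the image of $K_\varphi\otimes\mathcal O(-l)$. It has rank $s$. Write its degree as $-j$. By stability $jm\ge sp+1$, so $j\ge1$ and
$$sp\le\Bigl(1-\frac1{bm}\Bigr)jm.\tag{9}$$

Since $K_\varphi\subset H^0(F(l))$, Lemma 4.4(a) gives
$$\sum_\alpha(N_l-N_{l-j_\alpha})\le D\qquad\text{and}\qquad\dim H^0(F(l))-q\le D.$$
Because $D=o(N_l)$, the first inequality forces $j=o(l)$. It then yields
$$(1-o(1))\,jm\,\frac{N_l}l\le D.\tag{10}$$
These estimates are uniform in $\varphi\in Z$. In particular $D>0$, $\ jl^{m-1}=O(D)$, and eventually $D<N_{l-j}$.

By Lemma 4.4(b) there are $R$-independent elements $\sigma_1,\dots,\sigma_s\in H^0(F(j))\subset M_j$. Define $\varphi_\alpha\in R_{e-j}^*$ by $\varphi_\alpha(u)=\varphi(u\sigma_\alpha)$. The $u\in R_{l-j}$ with $u\sigma_\alpha\in K_\varphi$ form a subspace of codimension at most $D$. Hence
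$$h_{l-j}(\varphi_\alpha)\le D\quad\text{for all }\alpha.\tag{11}$$

For each $j$ that occurs, we count the tuples $(\sigma_1,\dots,\sigma_s,\varphi)\in M_j^s\times M_e^*$ in which the $\sigma_\alpha$ are independent and (11) holds.

* The choice of the $\sigma_\alpha$ contributes $s\dim M_j=O(j^m)=O(D)$ dimensions.
* By Lemma 4.2, the choice of the $\varphi_\alpha$ contributes $O\bigl((e/l)^{m-1}D\bigr)=o(a)D$ dimensions.
* For fixed independent $\sigma_\alpha$, the map $\varphi\mapsto(\varphi_\alpha)$ is linear and surjective. Its fibres have dimension $\dim M_e-sN_{e-j}$.

Furthermore $N_e-N_{e-j}=O(je^{m-1})=o(a)D$. The set $Z$ is covered by the projections of these finitely many families of tuples. So, for one of the values $j$ that occur,
$$\dim Z\le\dim M_e-sN_e+o(a)D.$$
By (6),
$$N_e\ge\frac{\dim M_e}b=\frac{a\dim M_l}b\ge aN_l\Bigl(1-\frac pl\Bigr).$$
Also $\dim M_e-asN_l=a(h+q-sN_l)=a(h-D)$. Combining these with (9) and (10) gives
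$$\dim Z\le ah-aD+a\,sp\,\frac{N_l}l+o(a)D\le ah-aD\Bigl(\frac1{bm}-o(1)\Bigr).$$
This is eventually less than $ah$, a contradiction. So (7) holds. ∎

### 4.3. Proof of Theorem C

Take $r_0(n)=\max\bigl(2^m,(C+1)^m\bigr)$, and assume $r_0(n)\le r<N_d$. Then $l\ge1$. By the minimality of $l$,
$$r<N_{e-1}/N_{l-1}\le(e/l)^m .$$
Hence $d\ge Cl$, and Proposition 4.1 applies.

Let $Q=R/I$, and let $S$ be the kernel of $R(-d)^r\to R$. By Theorem A, $S_t=0$ for $t<e$ and $Q_t=0$ for $t\ge e$. The $f_i$ are minimal generators, so $\operatorname{Tor}_i(Q,k)=\operatorname{Tor}_{i-2}(S,k)$ for $i\ge2$. Therefore, for $i\ge2$, the module $\operatorname{Tor}_i(Q,k)$ can be nonzero only in degrees $e+i-2$ and $e+i-1$. We compute both with the Koszul complex.

Since $S_{e-1}=0$,
$$\operatorname{Tor}_{p+2}(Q,k)_{e+p}=\ker\bigl(\Lambda^pV\otimes S_e\to\Lambda^{p-1}V\otimes S_{e+1}\bigr)=\ker\mu_p .$$
Since $Q_e=0$,
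$$\operatorname{Tor}_{p+1}(Q,k)_{e+p}=\frac{\Lambda^{p+1}V\otimes R_{e-1}}{\partial(\Lambda^{p+2}V\otimes R_{e-2})+\Lambda^{p+1}V\otimes I_{e-1}} .$$
The Koszul complex of $R$ is exact in positive degrees. So $\partial$ identifies this quotient with
$$M^p_e\Big/\sum_if_iM^p_l=\operatorname{coker}\mu_p .$$

By (6), $\dim M^p_e-r\dim M^p_l=\Delta_p$. Since $\mu_p$ has maximal rank, its cokernel has dimension $\max(\Delta_p,0)$ and its kernel has dimension $\max(-\Delta_p,0)$. These are the stated Betti numbers. Each internal degree occurs in at most one module of the resolution, so there are no ghost terms. ∎
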